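\documentclass[a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Ad}{Ad}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Dir}{\mathrm{Dir}_0}

\newtheorem{thm}{Theorem}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}
\title[Spectral multipliers and abnormal curves]{$L^p$ spectral multipliers and abnormal curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be a sublaplacian on a stratified group or on a compact equiregular sub-Riemannian manifold, of any step. We bound the smoothness needed in a Mihlin--H\"ormander theorem for $L$ in terms of the volume reached by nearly abnormal curves. The sharp order, half the topological dimension $d$, follows for arbitrary smooth metrics in several geometries. It holds in a local form whenever $d\le4$ and for all $2$-step distributions of rank $3$. It holds in the usual global form for the distribution orthogonal to a torus in any compact simple Lie group. On every $2$-step group we obtain the order $\max\{d,Q-r-1\}/2$, where $Q$ is the homogeneous dimension and $r$ is the least rank of a Levi form.
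\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a connected $d$-dimensional manifold with a smooth positive measure, and let $\D$ be a subbundle of $TM$ with a smooth metric. The sublaplacian $L$ is the self-adjoint operator associated with the form $\int|\nabla_\D v|^2$. Put $\D^1=\D$ and $\D^{j+1}=\D^j+[\D,\D^j]$. We assume that $\D$ is equiregular of step $\kappa\ge2$: the $\D^j$ are subbundles, and $\D^{\kappa-1}\ne\D^\kappa=TM$. Let $d_j$ be the rank of $\D^j/\D^{j-1}$, and set
\[
Q_j=\sum_i\min\{i,j\}\,d_i .
\]
Thus $Q_1=d$, while $Q=Q_\kappa$ is the homogeneous dimension. We consider two cases. In the \emph{compact case}, $M$ is a closed manifold. In the \emph{group case}, $M$ is a stratified group, $\D$ is its first layer, and all data are left-invariant.

Let $q=\infty$ in the compact case and $q=2$ in the group case, and fix a nonzero $\eta\in C_c^\infty(0,\infty)$. We say that \emph{the multiplier theorem of order $\sigma$ holds} if $F(\sqrt L)$ is of weak type $(1,1)$ and bounded on $L^p(M)$, $1<p<\infty$, for every even function $F$ such that
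\begin{equation}\label{eq:mh}
|F(0)|+\sup_{\lambda>0}\|\eta\,F(\lambda\,\cdot)\|_{W^s_q}<\infty\qquad\text{for some } s>\sigma,
\end{equation}
with norms controlled by this quantity. It holds \emph{locally} if this is true for those $F$ whose Fourier transform is supported in a fixed small interval around $0$. The local statement involves the wave equation for short times only.

Let $\Sigma\subseteq T^*M$ be the set of nonzero covectors that annihilate $\D$. The \emph{Levi form} of $\mu\in\Sigma$ is the alternating form $(X,Y)\mapsto\langle\mu,[X,Y]\rangle$ on $\D$. If all Levi forms have the same rank $r$, then the restriction to $\Sigma$ of the symplectic form has a kernel of dimension $d_1-r$, which defines the \emph{null foliation}. We call this foliation \emph{simple} if its tangent bundle is $\ker dI$ for a smooth map $I:\Sigma\to\R^k\setminus\{0\}$, homogeneous of degree $1$. This is automatic if $r=d_1$, and it is preserved when $\D$ is pulled back to a fibre bundle over $M$.

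\begin{thm}\label{thm:sharp}
The multiplier theorem of order $d/2$ holds in the following situations. In \textup{(i)} and \textup{(ii)}, $M$ is compact, and the metric and the measure are arbitrary.
\begin{enumerate}
\item[(i)] It holds locally if $d\le4$. It also holds locally if $\kappa=2$ and the Levi forms have constant rank $r\ge d_2-1$; this includes every $2$-step distribution of rank $3$.
\item[(ii)] It holds globally if $\kappa=2$, the Levi forms have constant rank $r\ge d_2-1$, and the null foliation is simple. It also holds globally if $M$ is a compact simple Lie group and $\D$ is the left-invariant distribution Killing-orthogonal to a torus.
\item[(iii)] It holds on every $2$-step group whose Levi forms have constant rank, on every $2$-step group whose Levi forms all have rank at least $d_2-1$, and on the Engel group.
\end{enumerate}
On an arbitrary $2$-step group the multiplier theorem of order $\max\{d,Q-r-1\}/2$ holds, where $r$ is the least rank of a Levi form.
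\end{thm}

The order $d/2$ cannot be lowered, by a theorem of Martini, M\"uller and Nicolussi Golo \cite{MMN}. Theorem~\ref{thm:sharp} rests on a general result, which is valid in every step and which we now describe.

A local frame $X_1,\dots,X_d$ with weights $w_1\le\dots\le w_d$ is \emph{adapted} if the $X_i$ with $w_i\le j$ span $\D^j$. Fix finitely many adapted frames, with $X_1,\dots,X_{d_1}$ orthonormal, defined near compact sets that cover $M$. In the group case take a single left-invariant frame. For $p\in M$ and small $\rho>0$ consider the chart
\[
\Phi_{p,\rho}(x)=\exp\Big(\sum_i\rho^{w_i}x_iX_i\Big)p .
\]
For $j\le d_1$, let $X_j^{p,\rho}$ be the pull-back of $\rho X_j$, let $a_j(x,\xi)=\langle\xi,X_j^{p,\rho}(x)\rangle$, and let $H_j$ be the Hamilton field of $a_j$. Write $a=(a_j)_j$. A path $z=(x,\xi)$ is \emph{$\delta$-abnormal} if, for some integrable control $u$,
\[
\dot z=\sum_ju_jH_j(z),\qquad |\xi(0)|=1,\qquad |a(z)|\le\delta\ \text{ along the path}.
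\]
For $\delta=0$ these are the abnormal extremals of sub-Riemannian geometry \cite{Mo}. Given $\ell>0$, consider the points $x$ reached by $\delta$-abnormal paths that satisfy $\int|u|\le\ell$ and start over the box
\[
B_\delta=\{x:|x_i|\le\delta^{2w_i/\kappa}\text{ for all }i\}.
\]
Let $E_{p,\rho}(\delta)$ be the Euclidean $\delta$-neighbourhood of this set of points. For $c\ge0$, we say that $(\mathrm S_c)$ holds if there are $\ell,\rho_0,C>0$ such that
\begin{equation}\tag{$\mathrm S_c$}
|E_{p,\rho}(\delta)|\le C\delta^c\qquad\text{for all } p\in M \text{ and } 0<\rho,\delta\le\rho_0 .
\end{equation}
This is a quantitative Sard property of the endpoint map, in the spirit of Yomdin's estimates for near-critical values \cite{YC}. It depends on $\D$ alone.

\begin{thm}\label{thm:general}
Assume $(\mathrm S_c)$, and let
\begin{equation}\label{eq:sigma}
\sigma=\frac12\max\Big\{d,\ \max_{2\le j\le\kappa}\Big(Q_j-\frac{cj}2\Big)\Big\}.
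\end{equation}
Then the multiplier theorem of order $\sigma$ holds in the group case, and it holds locally in the compact case. In particular, $\sigma<Q/2$ as soon as $c>0$, and $\sigma=\max\{d,Q-c\}/2$ in step $2$.
\end{thm}

The order $Q/2$ is due to Christ \cite{Ch} and to Mauceri and Meda \cite{MaMe} on groups; for manifolds see \cite{DOS}. M\"uller and Stein \cite{MS} and Hebisch \cite{He} reached $d/2$ on Heisenberg and related groups. Martini and M\"uller \cite{MM1} did so on the free group $N_{3,2}$, where every Levi form is degenerate. Their paper is the starting point of this one. Their method was extended to Heisenberg--Reiter groups \cite{Ma} and to $2$-step groups with $d\le7$ or $d_2\le2$ \cite{MM2}, and some order below $Q/2$ is known to suffice on each $2$-step group \cite{MM3}. Han and Yang \cite{HY} have recently treated the Engel group, so that this case of Theorem~\ref{thm:sharp} is only a new proof. On compact equiregular manifolds, the published sharp theorems concern invariant operators on spheres, with nondegenerate Levi forms \cite{CS,CKS,ACMM}.

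These sharp results use a group of symmetries of $L$, and most use an explicit spectral decomposition. Theorem~\ref{thm:general} needs neither. For example, Theorem~\ref{thm:sharp} contains the result of \cite{MM1} as the borderline case $r=2$, $d_2=3$, and it extends the local form of that result to every compact manifold whose tangent groups are $N_{3,2}$.

There are two limitations. First, we do not determine the optimal order for every $L$. On a product of four or more copies of the $3$-dimensional Heisenberg group, \eqref{eq:sigma} exceeds the order $d/2$ given by \cite{He}. Second, we make no global claim in case (i). On a compact manifold the long-time dynamics of the abnormal curves enters the estimates, and the hypotheses in (ii) serve to control it.

\section{Strategy of the proof}

We use the following standard facts (see \cite{Be,Me,St}). Sub-Riemannian balls of radius $\rho\le\operatorname{diam}M$ have measure comparable to $\rho^Q$. The heat kernel satisfies Gaussian upper bounds, and $\cos(\tau\sqrt L)$ propagates with speed at most $1$.

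In the chart $\Phi_{p,\rho}$, normalize the measure to have density $1$ at the origin. On $\{|x|\le3\}$, this measure and the fields $X_j^{p,\rho}$ depend smoothly on $(p,\rho)$ up to $\rho=0$, where they become those of the tangent group at $p$. The following properties hold uniformly in $(p,\rho)$.
\begin{itemize}
\item The boxes $\{|x_i|\le\varepsilon^{w_i}\}$ are comparable to balls of radius $\varepsilon$ about the origin.
\item The coefficient of $\partial_k$ in $X_j^{p,\rho}$ is a finite sum of smooth multiples of monomials $x^\alpha$ with $\sum_iw_i\alpha_i\ge w_k-1$.
\item The interior subelliptic estimates hold for the sublaplacian.
\end{itemize}

Long times are handled by first integrals. In the compact case, we say that \emph{condition \textup{(G)}} holds if $\kappa=2$, $d_2\le2d_1$, $(\mathrm S_{d_2})$ holds, and there is a smooth map $I:T^*M\setminus0\to\R^k\setminus\{0\}$, homogeneous of degree $1$, with two properties.
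\begin{enumerate}
\item[(G1)] For every section $X$ of $\D$, the Poisson bracket $\{\langle\cdot,X\rangle,I\}$ vanishes on $\Sigma$.
\item[(G2)] Uniformly in $p$, the set of $p'\in M$ such that $|I(z')-I(z)|\le\delta$ for some unit $z\in\Sigma_p$ and some $z'\in\Sigma_{p'}$ has measure $O(\delta^{d_2})$.
\end{enumerate}
Lengths of covectors refer to an auxiliary Riemannian metric. For a function $G$ on $\R$ set
\[
\|G\|_{q,\nu}=\|G\|_{L^q}+\sup_{|y|\notin[1/4,4]}(1+|y|)^\nu|G(y)| .
\]
In the compact case we always assume that $\lambda$ is at least half the first positive eigenvalue of $\sqrt L$. The main estimate is the following.

\begin{prp}\label{prp:l1}
Assume $(\mathrm S_c)$, and define $\sigma$ by \eqref{eq:sigma}. There is $\tau_0>0$ with the following property. For every $\epsilon>0$ there are $C,\nu$ such that
\begin{equation}\label{eq:l1}
\|G(\sqrt L/\lambda)\|_{1\to1}\le C R^{\sigma+\epsilon}\|G\|_{q,\nu}
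\end{equation}
for all $\lambda>0$, $R\ge1$, and even Schwartz functions $G$ with $\supp\widehat G\subseteq[-R,R]$, provided that $R\le\tau_0\lambda$ in the compact case. Under condition \textup{(G)}, the estimate holds with $\sigma=d/2$ and without this proviso.
\end{prp}

In the compact case the heat kernel bounds give $\|(1+L/\lambda^2)^{-Q/2}\|_{1\to2}\lesssim\lambda^{Q/2}$. So we always have the crude estimate
\begin{equation}\label{eq:crude}
\|G(\sqrt L/\lambda)\|_{1\to1}\lesssim\lambda^{Q/2}\|G\|_{\infty,Q}.
\end{equation}

\begin{cor}\label{cor:mh}
Theorem~\ref{thm:general} holds. Moreover, condition \textup{(G)} implies the global multiplier theorem of order $d/2$.
\end{cor}

\begin{proof}
We argue as in \cite{DOS}. By the theorem of Duong and McIntosh \cite{DM}, an $L^2$-bounded operator $T$ is of weak type $(1,1)$ if the kernels $K_\varrho$ of $T(1-e^{-\varrho^2L})$ satisfy
\begin{equation}\label{eq:dm}
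\sup_{\varrho>0,\,p\in M}\int_{\dist(p',p)>\varrho}|K_\varrho(p',p)|\,dp'<\infty .
\end{equation}
Let $F$ satisfy \eqref{eq:mh}, and let $T=F(\sqrt L)$. Take an even smooth $\psi$, supported in $\{1/2\le|y|\le2\}$, whose dyadic dilates sum to $1$ off the origin. Then $T(1-e^{-\varrho^2L})$ is the sum over dyadic $\lambda$ of $F_\lambda(\sqrt L/\lambda)$, where
\[
F_\lambda(y)=F(\lambda y)\,\psi(y)\,(1-e^{-\varrho^2\lambda^2y^2}).
\]
Let $F_\lambda=\sum_{R=1,2,4,\dots}F_{\lambda,R}$ be a Littlewood--Paley decomposition, where $\widehat{F_{\lambda,R}}$ is supported in $[-R,R]$ and vanishes on $[-R/4,R/4]$ if $R>1$. Because of the support of $F_\lambda$, we have $\|F_{\lambda,R}\|_{q,\nu}\lesssim R^{-s}\min\{1,\varrho^2\lambda^2\}$ for every $\nu$. By finite propagation speed, only the terms with $R\ge\varrho\lambda$ contribute to \eqref{eq:dm}. If $\epsilon<s-\sigma$, then \eqref{eq:l1} bounds their total contribution by a multiple of
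\[
\sum_\lambda\min\{1,\varrho^2\lambda^2\}\sum_{R\ge\max\{1,\varrho\lambda\}}R^{\sigma+\epsilon-s}\lesssim1 .
\]

For the local statement, suppose that $\supp\widehat F\subseteq[-\tau_0/8,\tau_0/8]$. If $R>\max\{1,\tau_0\lambda\}$, then only the frequencies beyond $R/8$ of the smooth function $\psi(y)(1-e^{-\varrho^2\lambda^2y^2})$ contribute to $F_{\lambda,R}$. Hence $\|F_{\lambda,R}\|_{\infty,Q}\le C_kR^{-k}\min\{1,\varrho^2\lambda^2\}$ for all $k$ and all $R>\tau_0\lambda$, and \eqref{eq:crude} takes care of these terms. The $L^p$ bounds follow by interpolation and duality.
\end{proof}

The lower bound of \cite{MMN} applies to the local statement too. Indeed, if $F$ is even and $\widehat F\in C_c^\infty$, then $F(\rho\,\cdot)$ is admissible for small $\rho$. In the charts $\Phi_{p,\rho}$, the operators $F(\rho\sqrt L)$ converge on test functions to the corresponding operator on the tangent group, because solutions of the wave equation depend continuously on the coefficients. After approximating general multipliers, one obtains the $L^p$ multiplier estimates of the same order on that group.

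We now outline the proof of Proposition~\ref{prp:l1} in step $2$, for $R\sim\lambda$. As in \cite{MM1}, the kernel is decomposed according to the size $\lambda T$ of the frequency transverse to $\D$, where $1\le T\le\lambda$. The squared $L^2$ norm of such a piece is about $\lambda^dT^{d_2}$. In \cite{MM1}, the factor $T^{d_2}$ is compensated by a weight in the central variables, which is handled through Laguerre identities. Here we show instead that the piece is concentrated on $E_{p,\rho}(\delta)$, with $\delta$ roughly $1/T$. By the Cauchy--Schwarz inequality, its $L^1$ norm is then at most about $(\lambda^dT^{d_2-c})^{1/2}$.

That singularities of subelliptic waves inside $\Sigma$ travel along abnormal extremals goes back to Melrose \cite{Me} and was developed by Letrouit \cite{Le}. We need a quantitative version, valid down to the scale of the uncertainty principle. It is proved by the classical positive commutator method, with a control distance on $T^*M$ as escape function.

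\section{Nearly abnormal curves}

In this section we verify the geometric hypotheses and deduce Theorem~\ref{thm:sharp}. Throughout, $\ell$ and $\delta$ are small.

\begin{lem}\label{lem:frames}
Condition $(\mathrm S_c)$ does not depend on the choice of the adapted frames, orthonormal or not.
\end{lem}

\begin{proof}
Two adapted frames are related by $X_i=\sum_{w_k\le w_i}c_{ik}X'_k$. In the chart $\Phi'_{p,\rho}$, the coefficients of $\rho^{w_i}X_i$ with respect to the fields $\rho^{w_k}X'_k$ are $\rho^{w_i-w_k}c_{ik}\circ\Phi'_{p,\rho}$. They form an invertible matrix, smooth up to $\rho=0$. Thus the transition maps between the two charts, and their inverses, are bounded in $C^\infty$ on a fixed neighbourhood of $0$. They send $B_\delta$ into $B_{C\delta}$, since boxes are comparable to balls.

On bounded sets of covectors we have $H_j=\sum_kc_{jk}H'_k+O(|a|)$. By Gronwall's inequality, a $\delta$-abnormal path for one frame lies within $O(\delta)$ of a path for the other frame, and the latter is $C\delta$-abnormal after its covector is normalized.
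\end{proof}

Boarotto, Nalon and Vittone \cite{BNV} proved that the abnormal set of a $2$-step group has codimension at least $r+1$. The next result is a quantitative form of their theorem.

\begin{prp}\label{prp:groups}
On a $2$-step group whose Levi forms have rank at least $r$, condition $(\mathrm S_c)$ holds for every $c<r+1$. If the rank is constant, then $(\mathrm S_{d_2})$ holds as well.
\end{prp}

\begin{proof}
The set $E=E_{p,\rho}(\delta)$ does not depend on $(p,\rho)$. Write the exponential coordinates as $(x,y)\in\R^{d_1}\times\R^{d_2}$, and define $J_\mu$ by $\langle J_\mu x,x'\rangle=\langle\mu,[x,x']\rangle$. For a skew-symmetric matrix $\omega$, define $y(\omega)$ by $\langle\mu,y(\omega)\rangle=\langle J_\mu,\omega\rangle$ for all $\mu$, using the Hilbert--Schmidt product. The linear map $\omega\mapsto y(\omega)$ is onto.

Along a $\delta$-abnormal path, the variable $\mu$ dual to $y$ is constant, $|\mu|\sim1$, and $\dot a=J_\mu\dot x$. Hence $J_\mu x=O(\delta)$ along the path. The increment of $y$ is $y(\omega)$, where $\omega=\frac14\int(\dot xx^T-x\dot x^T)$, and an integration by parts gives $J_\mu\omega=O(\delta)$. Consequently every point of $E$ can be written as $(x,y(\omega))$, where
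\begin{equation}\label{eq:constraints}
|x|+|\omega|\lesssim1,\qquad |J_\mu x|+|J_\mu\omega|\lesssim\delta
\end{equation}
for some $\mu$. The length of $\mu$ can be prescribed arbitrarily in $[1,2]$.

Suppose that the rank is constant. Then $[\ker J_\mu,\ker J_\mu]=0$, since otherwise a small perturbation of $\mu$ would raise the rank. Also, the nonzero singular values of $J_\mu$ are bounded below. So \eqref{eq:constraints} places $\omega$ within $O(\delta)$ of $\Lambda^2\ker J_\mu$, and $y(\omega)=O(\delta)$. This gives $(\mathrm S_{d_2})$.

In general, write $J_\mu=\sum_ib_i\,VS_iV^T$, where $V$ is orthogonal and $S_i=e_{2i}e_{2i-1}^T-e_{2i-1}e_{2i}^T$. Put $\omega_i=\langle\omega,VS_iV^T\rangle$, so that $b_i\omega_i=O(\delta)$. Choose dyadic numbers $\beta_i\sim\max\{|b_i|,\delta\}$. There are $O(|\log\delta|^{d_1})$ possibilities for $\beta=(\beta_i)_i$, and the tuple
\begin{equation}\label{eq:tuple}
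\big(x,\ \omega,\ \mu,\ V,\ (b_i/\beta_i)_i,\ (\beta_i\omega_i/\delta)_i,\ J_\mu x/\delta,\ \omega J_\mu V/\delta\big)
\end{equation}
has norm at most a constant $C$.

For fixed $\delta$ and $\beta$, let $W_\beta$ be the set of all tuples \eqref{eq:tuple} of norm at most $C$ with $1\le|\mu|\le2$. It is semialgebraic, of complexity bounded independently of $\delta$ and $\beta$. The images of the sets $W_\beta$ under the map $(x,y(\omega),|\mu|)$ cover $E\times[1,2]$. Choose a semialgebraic subset $\Gamma\subseteq W_\beta$ of bounded complexity that is mapped bijectively onto the image of $W_\beta$. Then $\dim\Gamma\le d+1$, and the $(d+1)$-dimensional measure of $\Gamma$ is $O(1)$ by the Cauchy--Crofton formula (see \cite{YC}). By the area formula, it suffices to prove that
\begin{equation}\label{eq:jacobian}
\big|dx_1\wedge\dots\wedge dx_{d_1}\wedge dy_1\wedge\dots\wedge dy_{d_2}\wedge d|\mu|\big|\lesssim\delta^{r+1}
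\end{equation}
on the smooth $(d+1)$-dimensional part of $\Gamma$, in the metric induced by the coordinates \eqref{eq:tuple}.

On $\Gamma$ we have $d(J_\mu x)=O(\delta)$. Moreover
\[
\langle y,d\mu\rangle=\langle\omega,dJ_\mu\rangle=\sum_i\omega_i\,db_i-2\langle\omega J_\mu V,dV\rangle .
\]
The right-hand side is $\delta$ times a fixed linear combination of forms $\zeta\,d\zeta'$, where $\zeta,\zeta'$ are among the coordinates \eqref{eq:tuple}. Its differential $\Omega=\sum_kdy_k\wedge d\mu_k$ is therefore $O(\delta)$.

Fix a point of $\Gamma$. The $r$-th singular value of $J_\mu$ is bounded below, and $J_\mu\,dx=d(J_\mu x)-J_{d\mu}x$. So, after a rotation of the $x$-coordinates, each of $dx_1,\dots,dx_r$ is a bounded combination of the $d\mu_k$ plus a form of size $O(\delta)$. Expand the form in \eqref{eq:jacobian} accordingly. Each nonzero term has $i$ factors of size $O(\delta)$, for some $i\le r$, and a further factor
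\[
dy_1\wedge\dots\wedge dy_{d_2}\wedge\bigwedge_{k\in K}d\mu_k=\pm\frac{\Omega^{|K|}}{|K|!}\wedge\bigwedge_{k\notin K}dy_k,\qquad |K|=r+1-i .
\]
This proves \eqref{eq:jacobian}.
\end{proof}

\begin{prp}\label{prp:constantrank}
Let $M$ be compact, let $\kappa=2$, and let the Levi forms have constant rank $r$. Then $(\mathrm S_{r+1})$ holds. If moreover $r\ge d_2-1$ and the null foliation is simple, then \textup{(G)} holds.
\end{prp}

\begin{proof}
Along $\Sigma$, the fields $H_j$ span the symplectic orthogonal $\mathcal H$ of $T\Sigma$. The vector $\sum_ju_jH_j$ is tangent to $\Sigma$ exactly when $u$ lies in the kernel of the Levi form. So $T\Sigma\cap\mathcal H$ is a bundle of rank $d_1-r$. It is integrable, being the kernel of a closed $2$-form.

Let $I$ be a vector-valued function on an open subset of $\Sigma$ with $\ker dI=T\Sigma\cap\mathcal H$. Its differential extends to the bundle $T\Sigma+\mathcal H$ so as to vanish on $\mathcal H$. Hence $I$ extends to a tubular neighbourhood in such a way that
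\begin{equation}\label{eq:firstintegral}
H_jI=0\ \text{ on }\Sigma,\qquad\text{and so}\qquad H_jI=O(|a|).
\end{equation}

By the constant rank theorem, in a compact part of $\Sigma$ each set $\{|I-I(z)|\le C\delta\}$ is covered by $O(\delta^{-(d_1-r)})$ balls of radius $\delta$. Let $z$ run through a $\delta$-net in the unit sphere of one fibre of $\Sigma$; such a net has $O(\delta^{-(d_2-1)})$ points. Project the resulting sets to the base. The $C\delta$-neighbourhood of their union has measure at most a multiple of
\begin{equation}\label{eq:count}
\delta^{d-(d_1-r)-(d_2-1)}=\delta^{r+1}.
\end{equation}

We apply this to the fields $X_j^{p,\rho}$, whose Levi forms have rank $r$ also for $\rho=0$. Near each unit covector of $\Sigma$ over the origin, the Frobenius theorem gives a map $I$ that depends smoothly on $(p,\rho)$. By compactness, finitely many such maps suffice, and all constants are uniform. A $\delta$-abnormal path starts within $O(\delta)$ of one of these covectors and stays within $O(\delta)$ of $\Sigma$. If $\ell$ is small, it stays in the domain of one map $I$, and \eqref{eq:firstintegral} shows that $I$ varies by $O(\delta)$ along it. Thus \eqref{eq:count} gives $(\mathrm S_{r+1})$.

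If the foliation is simple, then $I$ is defined on all of $\Sigma$, and the extension can be made homogeneous. We cut it off outside a conic neighbourhood of $\Sigma$ and append the component $|z|_\D^2/|z|$, where $|z|_\D$ is the norm of the restriction of $z$ to $\D$. The resulting map has no zeros and satisfies (G1), while (G2) follows from \eqref{eq:count}. Finally, $d_2\le r+1\le2d_1$.
\end{proof}

\begin{prp}\label{prp:compactgroups}
Let $M$ be a compact simple Lie group, and let $\D$ be the left-invariant distribution Killing-orthogonal to a nontrivial torus. Then \textup{(G)} holds.
\end{prp}

\begin{proof}
Regard $\mu\in\Sigma_e$ as an element of a Cartan subalgebra containing the Lie algebra of the torus. The rank of its Levi form is the number of roots that do not vanish at $\mu$. Any other root is either orthogonal to all of these or a difference of two of them. By irreducibility, these roots therefore span the dual of the Cartan subalgebra. As they come in opposite pairs, the rank is at least twice the rank of $M$. Hence $\kappa=2$, every Levi form has rank at least $2d_2$, and $2d_2\le d_1$.

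Let $I$ be the right trivialization of $T^*M$. It satisfies (G1), since left- and right-invariant fields commute. For a unit $\mu\in\Sigma_e$, let $\Theta_\mu(g)$ be the restriction of $\mu\circ\Ad_g$ to $\D_e$. At a zero $g$ of $\Theta_\mu$, the differential of $\Theta_\mu$ along $\D$ is the Levi form of $\mu\circ\Ad_g$, so it has rank at least $2d_2$. By compactness, $\{|\Theta_\mu|\le C\delta\}$ has measure $O(\delta^{2d_2})$, uniformly in $\mu$. For $p=e$, the set in (G2) lies in the union of these sets over a $\delta$-net of unit covectors $\mu$. Its measure is thus $O(\delta^{d_2+1})$. Other points $p$ are handled by left translation.

For $(\mathrm S_{d_2})$, Lemma~\ref{lem:frames} allows us to use a left-invariant frame, with structure constants $c_{ij}^k$. Then the $X_j^{p,\rho}$ are left-invariant fields of the local group with structure constants $\rho^{w_i+w_j-w_k}c_{ij}^k$. These groups form a compact family for $0\le\rho\le1$, and they all have the same Levi forms. The right-trivialized covector is constant along a $\delta$-abnormal path. So $E_{p,\rho}(\delta)$ is again covered by $O(\delta^{1-d_2})$ sets $\{|\Theta_\mu|\le C\delta\}$, now inside a small fixed neighbourhood of the identity, and the same count applies.
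\end{proof}

\begin{prp}\label{prp:engel}
If $d=4$ and $\kappa=3$, then $(\mathrm S_2)$ holds.
\end{prp}

\begin{proof}
By Engel's normal form \cite{Mo} and Lemma~\ref{lem:frames}, it suffices to consider the Engel group, with
\[
X_1=\partial_1,\qquad X_2=\partial_2+x_1\partial_3+\tfrac12x_1^2\partial_4 .
\]
These coordinates differ from the exponential ones by a fixed diffeomorphism that commutes with the dilations. Along a $\delta$-abnormal path, $\xi_2,\xi_3,\xi_4$ are constant, $|\xi_3|+|\xi_4|\sim1$, and $\xi_2+\xi_3x_1+\xi_4x_1^2/2=O(\delta)$. So $x_1$ ranges over an interval of length $O(\delta^{1/2})$. Since initially $x_i=O(\delta^{2w_i/3})$, we get $x_1=O(\delta^{1/2})$ throughout. The equations $\dot x_3=x_1u_2$ and $\dot x_4=x_1^2u_2/2$ then give $x_3=O(\delta^{1/2})$ and $x_4=O(\delta)$. Hence $|E_{p,\rho}(\delta)|\lesssim\delta^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
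If $\kappa=2$, no Levi form is zero. If in addition $d_1\le3$, then all of them have rank $2$, and $d_2\le3$. This covers the $2$-step distributions of rank $3$, and all cases with $d\le4$ except that of Proposition~\ref{prp:engel}. In that case $Q_2=6$, $Q_3=7$ and $c=2$, so \eqref{eq:sigma} gives $\sigma=2$. All the assertions now follow from Corollary~\ref{cor:mh} and Propositions~\ref{prp:groups}--\ref{prp:engel}.
\end{proof}

\section{Concentration estimates}

Let $N$ be a closed manifold with a smooth positive measure and an auxiliary Riemannian metric. Let $L=\sum_{j=1}^mX_j^*X_j$, where the real vector fields $X_j$ nowhere span the tangent space. As before, $a_j=\langle\cdot,X_j\rangle$ has Hamilton field $H_j$, and we write $H=(H_j)_j$. The first two results need no bracket condition. Their constants are uniform when the data range over a compact set in the $C^\infty$ topology.

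Fix $\theta>0$, and consider parameters $h,\delta\in(0,1]$, $t>0$ and $\Lambda\ge1$ with
\begin{equation}\label{eq:parameters}
(1+t)\,h\le h^\theta\delta^2,\qquad h\Lambda\le h^\theta\delta .
\end{equation}
Let $S_\delta$ be the class of functions $b$ on $T^*N$ that are constant outside a fixed compact set and satisfy $\partial^\alpha b=O(\delta^{-|\alpha|})$ for all $\alpha$. Let $\Op$ be the Weyl quantization on half-densities with Planck constant $h$, patched together by a quadratic partition of unity, so that $\Op(1)=1$.

Since $\delta\ge h^{(1-\theta)/2}$, the usual semiclassical calculus applies \cite[Chapters 4 and 14]{Zw}. The operators $\Op(b)$, $b\in S_\delta$, are uniformly bounded on $L^2$. Modulo operators of norm $O(h^\infty)$,
\begin{equation}\label{eq:calculus}
\begin{aligned}
\Op(b)\Op(b')&=\Op(bb'+h\delta^{-2}e),\\
[X_j,\Op(b)]&=\Op(H_jb+h\delta^{-2}e'),
\end{aligned}
\end{equation}
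where $e,e'\in S_\delta$ are supported in $\supp b\cap\supp b'$ and in $\supp b$, respectively. The size of the second remainder reflects the fact that the derivatives of $a_j$ are bounded independently of $\delta$.

We say that a function $v$ is $O(h^k)$ \emph{on} a set $Z\subseteq T^*N$ if $\|\Op(b)v\|_2\lesssim h^k$, uniformly for $b$ supported in $Z$ and bounded in $S_\delta$. If this holds for every $k$, then $v$ is \emph{negligible} on $Z$.

\begin{lem}\label{lem:elliptic}
If $\|L^kv\|_2\le C_kh^{-1}\Lambda^{2k}$ for all $k\ge0$, then $v$ and the $X_jv$ are negligible on $\{|a|\ge\delta\}$.
\end{lem}

\begin{proof}
Let $b\in S_\delta$ be supported in $\{|a|\ge\delta\}$. Its support is compact, because $\{a=0\}$ is unbounded. The symbol of $h^2L$ is $|a|^2+O(h)$, and $\partial^\alpha|a|^2=O(|a|^2\delta^{-|\alpha|})$ on $\supp b$. Hence $b_0=\delta^2b/|a|^2$ belongs to $S_\delta$, and
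\[
\Op(b)=\Op(b_0)\,\delta^{-2}h^2L+h\delta^{-2}\Op(e)+O(h^\infty),
\]
with $e\in S_\delta$ supported in $\supp b$. We iterate this identity. By \eqref{eq:parameters}, each iteration gains a factor $h^\theta$ when the operators are applied to $v$, so $\Op(b)v=O(h^\infty)$. Finally, $\Op(b)X_j=h^{-1}\Op(b')+O(h^\infty)$, with $b'\in S_\delta$ supported in $\supp b$.
\end{proof}

The next estimate says that a function on phase space changes slowly under the wave evolution if its derivatives along the $H_j$ are bounded near $\{a=0\}$. Its other derivatives may be as large as $1/\delta$.

\begin{prp}\label{prp:propagation}
Fix $A>0$ and a relatively compact open set $\cO\subseteq T^*N$. Let $f$ be real and smooth on $\cO$, and equal to $+\infty$ outside $\cO$. Assume that
\begin{enumerate}
\item[(a)] $\partial^\alpha f=O(\delta^{-|\alpha|})$ on $\cO$ for $\alpha\neq0$, and $\{f\le3+2At\}$ is compact;
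\item[(b)] on $\cO\cap\{|a|\le2\delta\}$, $|Hf|\le A$ and $\partial^\alpha Hf=O(\delta^{-|\alpha|})$ for all $\alpha$.
\end{enumerate}
Let $\phi$ satisfy $\|L^k\phi\|_2\le C_k\Lambda^{2k}$ for all $k\ge0$, and let $\phi$ be negligible on $\{f\ge1\}$. Let $Y$ be the $\delta$-neighbourhood of the projection to $N$ of
\[
Z=\{f\le3+2At,\ |a|\le2\delta\}.
\]
Then $\|\cos(\tau\sqrt L)\phi\|_{L^2(N\setminus Y)}=O(h^\infty)$, uniformly for $|\tau|\le t$.
\end{prp}

\begin{proof}
Let $0\le\tau\le t$. Put $v=L^{-1/2}\sin(\tau\sqrt L)\phi$ and
\[
U=(U_0,\dots,U_m)=(\partial_\tau v,X_1v,\dots,X_mv).
\]
Then $U_0=\cos(\tau\sqrt L)\phi$ and $\|U\|_2=\|\phi\|_2$. Since $t\le1/h$, Lemma~\ref{lem:elliptic} shows that $U$ is negligible on $\{|a|\ge\delta\}$. We have $\partial_\tau U_0=-\sum_jX_j^*U_j$ and $\partial_\tau U_j=X_jU_0$. So, for a real symbol $g$ depending on $\tau$,
\begin{equation}\label{eq:energy}
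\frac{d}{d\tau}\langle\Op(g)U,U\rangle=\langle\Op(\partial_\tau g)U,U\rangle-2\operatorname{Re}\sum_j\langle[X_j,\Op(g)]U_0,U_j\rangle .
\end{equation}

We prove by induction on $k$ that, for every $\beta\in(1,2]$, $U(\tau)$ is $O(h^{k\theta/2})$ on $\{f\ge\beta+2A\tau\}$. For $k=0$ this is clear. Assume it for $k$. Choose a smooth nondecreasing function $\gamma$, equal to $0$ near $(-\infty,1]$ and to $1$ near $[\beta,\infty)$, such that $\sqrt\gamma$ and $\sqrt{\gamma'}$ are smooth. By (a), $g=\gamma(f-2A\tau)$ is bounded in $S_\delta$, uniformly in $\tau$. If $e\in S_\delta$ is a matrix symbol supported in $\supp g$, then
\begin{equation}\label{eq:errors}
h\delta^{-2}|\langle\Op(e)U,U\rangle|\lesssim h\delta^{-2}h^{k\theta}.
\end{equation}
To see this, insert on both sides a slightly larger cutoff of the same form as $g$, and use the induction hypothesis.

Let $\chi_\delta$ be a smooth function of $|a|^2/\delta^2$ with values in $[0,1]$, equal to $1$ for $|a|\le\delta$ and to $0$ for $|a|\ge2\delta$. By \eqref{eq:calculus}, we may replace $[X_j,\Op(g)]$ in \eqref{eq:energy} by $\Op(H_jg)$, with an error of the form \eqref{eq:errors}. The part $(1-\chi_\delta)H_jg\in\delta^{-1}S_\delta$ contributes $O(h^\infty)$. What remains of the right-hand side of \eqref{eq:energy} is
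\[
-\big\langle\Op\big(\gamma'(f-2A\tau)\,P\big)U,U\big\rangle,\qquad
P=\begin{pmatrix}2A&\chi_\delta\,(Hf)^T\\ \chi_\delta\,Hf&2A\,\mathrm{Id}\end{pmatrix}.
\]
By (b), $P\ge A$, and the symmetric matrix $b=(\gamma'(f-2A\tau)P)^{1/2}$ belongs to $S_\delta$. The last expression therefore equals $-\|\Op(b)U\|_2^2\le0$, up to another error of the form \eqref{eq:errors}.

At $\tau=0$ we have $\Op(g)U=O(h^\infty)$. Integrating \eqref{eq:energy}, and using \eqref{eq:errors} and \eqref{eq:parameters}, we obtain
\[
\|\Op(\sqrt g)U(\tau)\|_2^2\lesssim(1+t)h\delta^{-2}h^{k\theta}\le h^{(k+1)\theta}.
\]
Since $g=1$ near $\{f\ge\beta+2A\tau\}$, this completes the induction.

Thus $U_0$ is negligible on $\{f\ge2+2At\}$ and on $\{|a|\ge\delta\}$. Let $b'$ be the product of $\chi_\delta$ with a smooth function of $f-2At$ that equals $1$ up to $2$ and vanishes beyond $3$. Then $U_0=\Op(b')U_0+O(h^\infty)$. As $b'$ is supported in $Z$, the function $\Op(b')U_0$ is $O(h^\infty)$ in $L^2(N\setminus Y)$.
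\end{proof}

We return to the setting of Proposition~\ref{prp:l1}. Fix $p\in M$. We have to estimate the $L^1$ norm of $G(\sqrt L/\lambda)$ applied to the point mass at $p$. Recall that
\begin{equation}\label{eq:wave}
G(\sqrt L/\lambda)=\frac1{2\pi}\int_{-R}^R\widehat G(\tau)\cos(\tau\sqrt L/\lambda)\,d\tau,\qquad
\|\widehat G\|_1\lesssim R^{1/2}\|G\|_{q,\nu}.
\end{equation}
Let $\tau_1\in(0,1]$ be a small constant, to be fixed below, and let $\tau_0=\tau_1\rho_0$. There are two regimes.

\emph{Short times:} the group case, or $R\le\tau_0\lambda$. We pass to the chart $\Phi_{p,\rho}$ with $\rho=R/(\tau_1\lambda)$, and replace $L$ by $\rho^2L$ and $\lambda$ by $\rho\lambda$. Now $\lambda=R/\tau_1$, and \eqref{eq:wave} involves times up to $t=\tau_1$. We multiply the fields $X_j^{p,\rho}$ by a cutoff that is supported in $\{|x|<3\}$ and equals $1$ on $\{|x|\le2\}$. We then regard them as fields on a flat torus $N$, to which the measure is extended. By finite propagation speed, if $\tau_1$ is small this does not affect $G(\sqrt L/\lambda)\phi$ for $\phi$ supported in $\{|x|\le1\}$.

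\emph{Long times:} (G) holds and $t=R/\lambda>\tau_0$. If $R\ge\lambda^Q$, then \eqref{eq:l1} follows from \eqref{eq:crude}. Otherwise we take $N=M$, write $L=\sum_jX_j^*X_j$ by means of a partition of unity, and use the coordinates $\Phi_{p,\rho_0}$ near $p$.

In both regimes we may thus assume that $1\le R\le\lambda^Q$ and $R=\lambda t$. We next decompose the point mass $\Dir$ at the origin.

Let $0<\epsilon\le1$ and $\Lambda=\lambda^{1+\epsilon}$. Let $\chi$ be smooth, supported in the unit ball of $\R^d$, and equal to $1$ on the ball of radius $1/2$. For $h=2^{-k}/\Lambda$, $k\ge0$, put $\chi^h(\xi)=\chi(h\xi)-\chi(2h\xi)$, omitting the second term when $k=0$. Let $\phi_h$ be $\chi(x)$ times the inverse Fourier transform of
\[
\chi(\Lambda^{-w_1}\xi_1,\dots,\Lambda^{-w_d}\xi_d)\,\chi^h(\xi).
\]
Only the $O(1+\log\lambda)$ values of $h$ with $\Lambda\le1/h\lesssim\Lambda^\kappa$ occur. We can write
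\begin{equation}\label{eq:bump}
\phi_h(x)=m_h\,\chi(x)\,\psi_h(n_1x_1,\dots,n_dx_d),\qquad n_i=\min\{1/h,\Lambda^{w_i}\},\quad m_h=\prod_in_i,
\end{equation}
where the $\psi_h$ form a bounded family of Schwartz functions.

\begin{lem}\label{lem:pieces}
If $\nu$ is large enough, depending on $\epsilon$, then
\begin{align}
\Big\|G(\sqrt L/\lambda)\Big(\Dir-\sum_h\phi_h\Big)\Big\|_2&\lesssim\|G\|_{q,\nu},\label{eq:remainder}\\
\|L^k\phi_h\|_2&\le C_k\Lambda^{2k}m_h^{1/2}\qquad(k\ge0),\label{eq:lowenergy}\\
\|G(\sqrt L/\lambda)\phi_h\|_2&\lesssim m_h^{1/2}\|G\|_{q,\nu}.\label{eq:plancherel}
\end{align}
\end{lem}

\begin{proof}
We may assume that $\|G\|_{q,\nu}=1$. To prove \eqref{eq:remainder} we argue by duality. Let $v=\overline G(\sqrt L/\lambda)v_0$ with $\|v_0\|_2=1$. Then $\|(L/\lambda^2)^iv\|_2\lesssim R^{1/2}$ for $2i\le\nu$.

Pass to the variables $\lambda^{w_i}x_i$, which amounts to dividing the scale of the chart by $\lambda$. Given $k$, the subelliptic estimates show, for $\nu$ large, that $v$ has $C^k$ norm $O(\lambda^C)$ on the unit ball in these variables. Here $C$ does not depend on $k$. The same bound holds for the product of $v$ with the cutoff and with the density of the measure. Apart from the cutoff, $\sum_h\phi_h$ is now a fixed Schwartz function, contracted by the factor $\lambda^{\epsilon w_i}$ in the $i$-th variable. It has integral $1$ and vanishing higher moments, and its $L^2$ norm outside the unit ball is $O(\lambda^{-\infty})$. By Taylor's formula, the pairing of $v$ with $\Dir-\sum_h\phi_h$ is $O(\lambda^{C-\epsilon k})$. Taking $k$ large gives \eqref{eq:remainder}.

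Suppose that $\sum_iw_i\alpha_i\ge w_k-1$. If $n_i=1/h$ for some $i$ with $\alpha_i>0$, then $n^{-\alpha}n_k\le1$. Otherwise $n^{-\alpha}n_k\le\Lambda^{1-w_k}\Lambda^{w_k}=\Lambda$. Hence, in the variables $n_ix_i$, the fields $\Lambda^{-1}X_j$ have coefficients of uniformly polynomial growth, together with all their derivatives. So \eqref{eq:lowenergy} follows from \eqref{eq:bump}.

For $q=\infty$, \eqref{eq:plancherel} is now immediate. In the group case we compute on the group itself and use a commutator argument of Putnam's type \cite{Pu}. Let $G_0$ be the product of $G$ with a cutoff in $C_c^\infty(0,\infty)$ that equals $1$ on $[1/4,4]$. Since $G-G_0$ is $O(1)$ on $[0,\infty)$, it suffices to treat $G_0$. The function $\Gamma(y)=\int_0^y|G_0(y')|^2\,dy'/y'$ is $O(1)$. Put $\phi_h^\varrho(x)=\varrho^{Q/2}\phi_h(\varrho^{w_1}x_1,\dots,\varrho^{w_d}x_d)$. By homogeneity,
\[
\langle\Gamma(\varrho\sqrt L/\lambda)\phi_h,\phi_h\rangle=\langle\Gamma(\sqrt L/\lambda)\phi_h^\varrho,\phi_h^\varrho\rangle .
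\]
Differentiating at $\varrho=1$ and using \eqref{eq:bump}, we get
\[
\|G_0(\sqrt L/\lambda)\phi_h\|_2^2\lesssim\|\phi_h\|_2\,\Big\|\Big(\frac Q2+\sum_iw_ix_i\partial_i\Big)\phi_h\Big\|_2\lesssim m_h .\qedhere
\]
\end{proof}

It remains to choose the escape functions and to add up the pieces.

\begin{proof}[Proof of Proposition~\ref{prp:l1}]
Fix $h$, and set
\[
\delta=\lambda^\epsilon\max\big\{h\Lambda,\ ((1+t)h)^{1/2}\big\},\qquad\phi=m_h^{-1/2}\phi_h .
\]
We claim that there is a set $Y\subseteq N$, outside which $\cos(\tau\sqrt L)\phi$ has $L^2$ norm $O(\lambda^{-\infty})$ for $|\tau|\le t$, such that
\begin{equation}\label{eq:volume}
|Y|\lesssim\delta^c\ \text{ for short times},\qquad |Y|\lesssim(t\delta)^{d_2}\ \text{ for long times}.
\end{equation}

If $(1+t)\delta$ exceeds a small constant, take $Y=N$. Otherwise $\lambda$ is large, $h<1/\Lambda$, and \eqref{eq:parameters} holds with $\theta=\epsilon/(3\kappa)$. The function $\phi$ is then negligible on each of the following sets.
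\begin{itemize}
\item On $\{|a|\ge\delta\}$, by \eqref{eq:lowenergy} and Lemma~\ref{lem:elliptic}.
\item On $\{|\xi|\notin[1/5,2]\}$, by the support of $\chi^h$.
\item On $\{\dist(x,B_\delta)\ge\delta\}$, where the distance is Euclidean. This follows from \eqref{eq:bump}, because $h\le\lambda^{-\epsilon}\delta$ and $\Lambda^{-1}\lesssim\lambda^{-2\epsilon/\kappa}\delta^{2/\kappa}$.
\end{itemize}
Hence $\phi$ is negligible on the complement of
\[
Z_0=\{\dist(x,B_\delta)\le2\delta,\ \ 1/6\le|\xi|\le3,\ \ |a|\le2\delta\}.
\]

\emph{Short times.} Let $\cO=\{|x|<1,\ 1/10<|\xi|<10\}$, and let $C_1$ be a large constant. Consider paths in $T^*N=N\times\R^d$ that start in $Z_0$ and satisfy
\[
\dot z=\sum_ju_jH_j(z)+v,\qquad u=0\ \text{ wherever }|a(z)|\ge C_1\delta .
\]
Let $f_0(z)$ be the infimum of $\int(|u|/\tau_1+|v|/\delta)$ over all such paths that end at $z$. Then $f_0$ vanishes on $Z_0$ and has Lipschitz constant $1/\delta$. Moreover $|Hf_0|\le1/\tau_1$ almost everywhere on $\{|a|<C_1\delta\}$.

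Let $f=f_0*\zeta_\delta$, where $\zeta_\delta$ is a standard mollifier supported in the ball of radius $\delta/2$. Then $|f-f_0|\le1/2$, so $\phi$ is negligible on $\{f\ge1\}$. The derivative bounds in condition (a) of Proposition~\ref{prp:propagation} are clear. Furthermore,
\[
H_jf(z)=\int\zeta_\delta(z-z')\,\big[H_jf_0(z')+(H_j(z)-H_j(z'))\cdot\nabla f_0(z')\big]\,dz' .
\]
If $C_1$ is large enough, this formula gives (b) with $A=C_2/\tau_1$, where $C_2$ does not depend on $\tau_1$.

Since $t=\tau_1$, each point of $\{f\le3+2At\}$ is reached by a path with
\[
\int|u|\le C_3\tau_1,\qquad\int|v|\le C_3\delta,\qquad C_3=4+2C_2 .
\]
Fix $\tau_1$ so small that $C_3\tau_1\le\ell$ and that, for small $\delta$, all these paths stay in a fixed compact subset of $\cO$. Then Proposition~\ref{prp:propagation} applies to the restriction of $f$ to $\cO$ and produces a set $Y$.

Along the paths just described we have $|a|=O(\delta)$, because only $v$ acts where $|a|\ge C_1\delta$. Move the initial point by at most $2\delta$ so that it lies over $B_\delta$, and drop the term $v$. By Gronwall's inequality the path changes by $O(\delta)$. After its covector is normalized, the new path is $C\delta$-abnormal. Therefore $Y\subseteq E_{p,\rho}(C\delta)$, and $(\mathrm S_c)$ gives \eqref{eq:volume}.

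\emph{Long times.} Let $I$ be as in (G). Mollify the function $\delta^{-1}\dist(\cdot,I(Z_0))$ on $\R^k$ at scale $\delta/2$, and let $f$ be the composition of the result with $I$. Then $f\le1/2$ on $Z_0$. Since $|I(z)|\sim|z|$ and $(1+t)\delta$ is small, condition (a) holds on a fixed set $\cO=\{C^{-1}<|z|<C\}$. The functions $a_i$ generate the ideal of $\Sigma$. So, by (G1), each $H_jI$ is a combination of the $a_i$ with smooth coefficients, and this gives (b).

Let $Y$ be the set given by Proposition~\ref{prp:propagation}. As $\kappa=2$, the set $Z_0$ lies within $O(\delta)$ of $\Sigma_p$. The set $Z$ lies within $O(\delta)$ of $\Sigma$. By homogeneity, for each $p'\in Y$ there are thus a unit $z\in\Sigma_p$ and a $z'\in\Sigma_{p'}$ with $|I(z')-I(z)|\lesssim t\delta$. Now (G2) gives \eqref{eq:volume}, and the claim is proved.

We use the Cauchy--Schwarz inequality and \eqref{eq:plancherel} on $Y$, and \eqref{eq:wave} outside $Y$. This yields
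\[
\|G(\sqrt L/\lambda)\phi_h\|_1\lesssim\big((m_h|Y|)^{1/2}+1\big)\|G\|_{q,\nu}.
\]

For short times, write $1/h\sim\Lambda^y$ with $1\le y\le\kappa$. By \eqref{eq:bump} and \eqref{eq:volume},
\[
m_h|Y|\lesssim\lambda^{c\epsilon}\Lambda^{e(y)},\qquad e(y)=\sum_i\min\{y,w_i\}-c\min\{y-1,y/2\}.
\]
The function $e$ is affine between consecutive integers. It satisfies $e(1)=d$ and $e(j)=Q_j-cj/2$ for $2\le j\le\kappa$. Hence $e\le2\sigma$, and $m_h|Y|\lesssim R^{2\sigma+C\epsilon}$ because $\lambda\sim R$.

For long times we have $\kappa=2$, so $h\gtrsim\Lambda^{-2}$ and $\delta\lesssim\lambda^\epsilon t^{1/2}h\Lambda$. Also $m_h\le\Lambda^{d_1}h^{-d_2}$. The hypothesis $d_2\le2d_1$ means that $3d_2/2\le d$, and so
\[
m_h|Y|\lesssim\lambda^{C\epsilon}\lambda^d\,t^{3d_2/2}\lesssim R^{d+C\epsilon}.
\]

In both regimes we sum over the $O(1+\log R)$ values of $h$ and add the remainder \eqref{eq:remainder}. All constants are uniform in $p$, and $\epsilon$ is arbitrarily small. This proves \eqref{eq:l1}.
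\end{proof}

\end{document}
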